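\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=26mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em,itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ddbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
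\DeclareMathOperator{\Ree}{Re}

\title[Convexity, finite type, and the Bergman projection]{Convexity, finite type, and $L^p$ regularity\\ of the Bergman projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we study what remains of the $L^p$ theorem of McNeal and Stein for the Bergman projection when one of its two hypotheses, convexity or finite type, is removed. We prove that convexity alone gives an interval of exponents. For every $n$ there is $p_n>2$ such that the Bergman projection of every bounded $\C$-convex domain in $\C^n$ is bounded on $L^p$ for $p_n'\le p\le p_n$. No boundary regularity is assumed, and the norm is bounded in terms of $n$ only. The proof uses the logarithm of the Bergman kernel as a weight, together with a covering built from the radii of the largest complex discs in the domain.

Finite type alone gives no exponent other than $2$. For every $n\ge3$ we exhibit pseudoconvex domains in $\C^n$ with real-analytic boundary on which the Bergman and Szeg\H o projections are unbounded on $L^p$ for every $p\ne2$ and on every H\"older space. For the Bergman projection, the loss of integrability is close to the largest possible one. Finally, we show that the interval cannot be all of $(1,\infty)$ on smoothly bounded convex domains in $\C^n$, $n\ge4$.
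\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $D\subset\C^n$ be a bounded domain. The Bergman projection $P_D$ is the orthogonal projection of $L^2(D)$ onto the space $A^2(D)$ of square-integrable holomorphic functions. Its behavior on $L^p(D)$ depends on the geometry of the boundary. It is bounded for all $1<p<\infty$ on strongly pseudoconvex domains \cite{PS77}, on pseudoconvex domains of finite type in $\C^2$ \cite{NRSW89,McN94}, and on convex domains of finite type in every dimension \cite{McN94,MS94}. The last theorem has two hypotheses, and it is a long-standing problem to decide what each of them gives without the other. To our knowledge, it was not known whether finite type suffices for $L^p$ boundedness when $n\ge3$. Nor was it known whether an arbitrary bounded convex domain in $\C^n$, $n\ge2$, admits even one exponent $p\ne2$. In this article, we answer both questions. The first answer is negative and the second is positive.

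The idea comes from a recent article of Sarkar \cite{Sar26} on subelliptic estimates. On a $\C$-convex domain, he takes the logarithm of the Bergman kernel as an explicit plurisubharmonic potential. Its gradient is controlled by its own Hessian, and this Hessian is controlled by the radii of the largest complex discs in the domain. He turns these facts into Sobolev estimates for the $\ddbar$-Neumann problem. We turn them into a spectral gap for a sum of local Bergman projections, and the gap survives a small change of the exponent. We then show that on a domain of finite type the same radii can vary too much for any such estimate to hold.

\subsection{The main theorem}
We begin with the terminology. A domain is \emph{$\C$-convex} if each of its nonempty sections by a complex affine line is connected and simply connected. Convex domains are $\C$-convex. \emph{Finite type} is meant in the sense of D'Angelo \cite{DAn82}: at each boundary point, the normalized orders of contact of holomorphic curve germs with the boundary are bounded. We say that $P_D$ is \emph{bounded on $L^p$} if $\norm{P_Df}_p\le C\norm f_p$ for all $f\in L^2\cap L^p$, and we write $\norm{P_D}_p$ for the least such $C$. Since $P_D$ is self-adjoint, $\norm{P_D}_p=\norm{P_D}_{p'}$ for $1<p<\infty$, where $p'$ is the conjugate exponent.

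Our main result separates the roles of the two hypotheses.

\begin{theorem}[Convexity, finite type, and $L^p$ regularity]\label{thm:main}
The following statements hold.
\begin{enumerate}
\item For every $n\ge1$ there are $p_n>2$ and $C_n<\infty$ such that
\[
 \norm{P_D}_p\le C_n,\qquad p_n'\le p\le p_n,
\]
for every bounded $\C$-convex domain $D\subset\C^n$.
\item For every $n\ge3$ there is a bounded pseudoconvex domain in $\C^n$ of finite type, with real-analytic boundary, whose Bergman projection is unbounded on $L^p$ for every $p\in(1,\infty)$ with $p\ne2$.
\item For every $n\ge4$ there is a bounded convex domain in $\C^n$ with $C^\infty$ boundary whose Bergman projection is unbounded on $L^p$ for every finite $p\ge(3n-5)/(n-3)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The dimension in (ii) is the least possible one, by the results in $\C^2$ quoted above. In $\C^3$ one may take
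\[
 \{|w|^2+|z_1|^4|z_2|^2+(|z_1|^2+|z_2|^2)^4<1\}.
\]
We do not determine the largest admissible $p_n$ in (i), and we do not decide whether a domain as in (iii) exists for $n=2$ or $n=3$.
\end{remark}

\subsection{The directional radius}
For $z\in D$ and $v\ne0$, let
\[
 r_D(z;v)=\sup\{r>0:z+\lambda v/|v|\in D\text{ whenever }|\lambda|<r\}.
\]
Write $K_D(z)=K_D(z,z)$ for the Bergman kernel on the diagonal, and $\LL^\psi(z;v)$ for the Levi form of a function $\psi$. The Bergman metric is given by $\beta_D(z;v)^2=\LL^{\log K_D}(z;v)$.

On a $\C$-convex domain, $|v|/r_D(z;v)$ is a norm in $v$ that varies slowly with $z$ and is comparable to $\beta_D(z;v)$. This has two consequences. The domain is covered, with bounded overlap, by ellipsoids of unit size for the Bergman metric (Lemma~\ref{lem:cover}). Moreover, $\log K_D$ has self-bounded gradient, that is,
\begin{equation}\label{eq:sbg}
 |\partial\log K_D(z)(v)|^2\le A\,\beta_D(z;v)^2,\qquad z\in D,\quad v\in\C^n,
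\end{equation}
with $A$ depending only on $n$ (Lemma~\ref{lem:sbg}). Part (i) follows from these two facts.

In the domains of part (ii), the directional radius at a fixed depth changes by a power of the depth along a complex line. The part of the domain near this line splits into a chain of cells whose volumes differ greatly. One monomial has the same $L^2$ mass in each cell, and the projection uses it to carry mass from the largest cell to the smallest. On these domains \eqref{eq:sbg} fails (Proposition~\ref{prop:no-sbg}).

\subsection{Estimates without boundary regularity}
The analytic step in part (i) uses no convexity, so we state it separately. If $\psi$ is strictly plurisubharmonic and $\alpha=\sum\alpha_i\,d\bar z_i$, put $|\alpha|_\psi=\sup\{|\sum\alpha_i\bar v_i|:\LL^\psi(z;v)\le1\}$.

\begin{theorem}[From local to global $L^p$ bounds]\label{thm:local-global}
Let $D\subset\C^n$ be a bounded pseudoconvex domain, and let $\psi\in C^\infty(D)$ be strictly plurisubharmonic with $|\partial\psi(v)|^2\le A\,\LL^\psi(\cdot\,;v)$. Suppose that $(E_i)$ is a locally finite cover of $D$ by subdomains with the following properties.
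\begin{enumerate}
\item No point lies in more than $N$ of the sets $E_i$.
\item $\norm{P_{E_i}}_4\le M$ for every $i$.
\item There are nonnegative $\chi_i\in C_c^\infty(E_i)$ with $\sum\chi_i=1$ and $|\ddbar\chi_i|_\psi\le G$.
\end{enumerate}
Then there are $p_*>2$ and $C$, depending only on $A$, $N$, $M$ and $G$, such that $\norm{P_D}_p\le C$ for $p_*'\le p\le p_*$.
\end{theorem}

\subsection{The loss at finite type}\label{sec:intro-loss}
Let $n\ge3$ and $k=n-2$, and write points of $\C^n$ as $(z,w)$ with $z=(z_1,z')\in\C\times\C^k$. For integers $a\ge2$ and $b\ge a+2$, put
\begin{equation}\label{eq:domain}
 \varphi(z)=|z_1|^{2a}|z'|^2+|z|^{2b},\qquad
 \Omega_{a,b}=\{|w|^2+\varphi(z)<1\}.
\end{equation}
We attach to this domain the numbers
\begin{equation}\label{eq:sigma}
 j=ak-1,\qquad \sigma_0=k-\frac{j(b-1)}{ab},\qquad \sigma_1=k-\frac jb.
\end{equation}
Note that $\sigma_1-\sigma_0=j(b-1-a)/(ab)>0$. The Szeg\H o projection is the orthogonal projection of $L^2(\partial\Omega_{a,b})$, formed with surface measure, onto the Hardy space. For $s=l+\theta$, with $l$ a nonnegative integer and $0\le\theta<1$, we write $C^s$ for the H\"older space $C^{l,\theta}$ on the closed domain or on its boundary.

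The next theorem is a quantitative form of part (ii), and it covers both projections.

\begin{theorem}[Loss of integrability and of smoothness]\label{thm:loss}
The domain $\Omega_{a,b}$ is pseudoconvex, with real-analytic boundary of type at most $2b$. Let $\Pi$ be its Bergman projection and $\nu=1$, or let $\Pi$ be its Szeg\H o projection and $\nu=0$.
\begin{enumerate}
\item If $2<p,q\le\infty$ and
\begin{equation}\label{eq:loss}
 (\nu+\sigma_1)\Bigl(\frac12-\frac1q\Bigr)>(\nu+\sigma_0)\Bigl(\frac12-\frac1p\Bigr),
\end{equation}
then $\Pi$ does not map $L^p$ into $L^q$. For $p=\infty$, it does not map $C^0$ into $L^q$.
\item If $s,t\ge0$ and $t>s-(\sigma_1-\sigma_0)/2$, then $\Pi$ does not map $C^s$ into $C^t$.
\end{enumerate}
In particular, $\Pi$ is unbounded on $L^p$ for every $p\in(1,\infty)$ with $p\ne2$, and on every $C^s$.
\end{theorem}

Letting the parameters grow, we obtain the following.

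\begin{corollary}\label{cor:loss}
Let $n\ge3$ and $2<p,q\le\infty$.
\begin{enumerate}
\item If $(n-1)(\frac12-\frac1q)>\frac12-\frac1p$, then the Bergman projection of some $\Omega_{a,b}\subset\C^n$ does not map $L^p$ into $L^q$.
\item The Szeg\H o projection of some $\Omega_{a,b}\subset\C^n$ maps a continuous function to a function that is not in $L^q$.
\end{enumerate}
\end{corollary}

The factor $n-1$ cannot be replaced by a number larger than $n+1$ for any family of smoothly bounded domains with plurisubharmonic defining functions (Proposition~\ref{prop:upper}).

\subsection{Relation to earlier work}
For the history of the problem we refer to Zeytuncu's survey \cite{Zey20}. The positive results on smooth domains quoted above rest on pointwise estimates for the kernel and its derivatives. They were extended to the Szeg\H o projection of convex domains of finite type in \cite{MS97}, and to further classes of finite type domains by Charpentier and Dupain \cite{CD06}. For $n=1$, the $\C$-convex domains are the simply connected ones, and an interval of exponents independent of the domain is known from conformal mapping, see Hedenmalm \cite{Hed02}. In higher dimensions and without smoothness, Chen \cite{Che17} proved that $K_D(\cdot,w)\in L^p$ for some $p>2$ on a class that contains the convex domains. This is necessary for the $L^p$ boundedness of $P_D$, and our proof does not use it.

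The earlier pseudoconvex counterexamples known to us are not of finite type. They include the smooth worm domains of Barrett and \c Sahuto\u glu \cite{BS12}, and the nonsmooth domains of Zeytuncu \cite{Zey13} and of Edholm and McNeal \cite{EM17}, on which only $p=2$ is admissible. Recently Du \cite{Du26} showed that bounded solvability of the $\ddbar$-equation can fail at finite type, and Edigarian \cite{Edi26} showed that the Carath\'eodory and Kobayashi metrics need not be comparable there. Those results do not concern the projections.

We list the ideas that we borrow. The metric and kernel estimates on $\C$-convex domains are due to Nikolov, Pflug and Zwonek \cite{NPZ11}. The inequality \eqref{eq:sbg} on these domains is due to Zimmer \cite[Proposition~4.12]{Zim21}. Its proof with a dimensional constant, and the formula for the directional radius in terms of supporting hyperplanes, are taken from Sarkar \cite{Sar26}. The covering is the usual one for slowly varying norms \cite[Section~1.4]{Hor83}. Gluing local holomorphic approximations by solving a $\ddbar$-equation is familiar from the work of Luecking \cite{Lue92} and Zimmer \cite{Zim23} on Hankel operators. A sum of local projections is the additive Schwarz operator of numerical analysis \cite{TW05}, and interpolating a spectral gap against exponential growth in $L^p$ is a standard device for semigroups. Testing a projection on functions with one Fourier mode goes back at least to Dostani\'c \cite{Dos04} and Zeytuncu \cite{Zey13}. Chains of cells of equal mass are responsible for the logarithm in Herbort's example \cite{Her83}, where the cells have equal volume. Part (iii) transplants an obstruction found by B\'ekoll\'e and Bonami \cite{BB95} on the tube over the light cone.

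\subsection{Plan of the paper}
Part~\ref{part:positive}, consisting of Sections~\ref{sec:cover} to~\ref{sec:convex}, contains the positive results. We construct the covering, prove Theorem~\ref{thm:local-global}, and deduce Theorem~\ref{thm:main}(i). Part~\ref{part:negative}, consisting of Sections~\ref{sec:finite} to~\ref{sec:smooth}, contains the counterexamples. We prove Theorem~\ref{thm:loss}, compare it with weighted $L^2$ estimates, and finish the proof of Theorem~\ref{thm:main}.

\part{Estimates on \texorpdfstring{$\C$}{C}-convex domains}\label{part:positive}

\section{Directional radii and a covering by ellipsoids}\label{sec:cover}

In this section, we verify the geometric hypotheses of Theorem~\ref{thm:local-global}. Throughout, $D\subset\C^n$ is a bounded $\C$-convex domain, and all constants depend only on $n$. Every boundary point of $D$ lies on a complex affine hyperplane that misses $D$, and $D$ is pseudoconvex \cite{APS04}. We put $q(z;v)=|v|/r_D(z;v)$ for $v\ne0$, and $q(z;0)=0$.

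\begin{result}[Nikolov--Pflug--Zwonek \cite{NPZ11}]\label{res:npz}
There are $c_1,c_2>0$, depending only on $n$, such that for all $z\in D$ and $v\in\C^n$,
\begin{gather}
 \tfrac14q(z;v)\le\beta_D(z;v)\le c_1q(z;v),\label{eq:npz-metric}\\
 K_D(z)\,\Vol\{v:\beta_D(z;v)<1\}\ge c_2.\label{eq:npz-kernel}
\end{gather}
\end{result}

The comparison \eqref{eq:npz-metric} follows from Proposition~1 and Theorem~12 of \cite{NPZ11}, since the Bergman metric dominates the Carath\'eodory metric. The inequality \eqref{eq:npz-kernel} follows from Theorem~13 and Proposition~14 there. In a minimal basis with radii $\tau_i$, these give $K_D(z)\ge c\prod\tau_i^{-2}$ and $\beta_D(z;v)\le C\sum|v_i|/\tau_i$.

We shall work with the Hermitian norms and ellipsoids
\[
 \norm v_z=8\beta_D(z;v),\qquad E(z,t)=\{\zeta\in\C^n:\norm{\zeta-z}_z<t\}.
\]
The first lemma says that these norms change by a bounded factor on each unit ellipsoid.

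\begin{lemma}[Slow variation]\label{lem:slow}
There is $L\ge1$ such that, for every $z\in D$, the ellipsoid $E(z,1)$ lies in $D$ and
\[
 L^{-1}\norm v_z\le\norm v_\zeta\le L\norm v_z,\qquad \zeta\in E(z,1),\quad v\in\C^n.
\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the family of nonconstant complex affine functions without zeros in $D$, and write $d\phi$ for the linear part of $\phi\in\mathcal F$. As in \cite[Lemma~2.1]{Sar26}, we have
\begin{equation}\label{eq:support}
 q(z;v)=\sup_{\phi\in\mathcal F}\frac{|d\phi(v)|}{|\phi(z)|}.
\end{equation}
Indeed, $\phi(z)+\lambda\,d\phi(v)$ does not vanish for $|\lambda|q(z;v)<1$, so each quotient is at most $q(z;v)$. Equality holds when $\phi$ vanishes at a boundary point nearest to $z$ on the line $z+\C v$.

Let $\zeta\in E(z,1)$. By \eqref{eq:npz-metric}, $q(z;\zeta-z)<1/2$, and hence $\zeta\in D$. By \eqref{eq:support}, $|\phi(\zeta)-\phi(z)|\le|\phi(z)|/2$ for every $\phi\in\mathcal F$. A second application of \eqref{eq:support} gives
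\[
 \tfrac23q(z;v)\le q(\zeta;v)\le2q(z;v).
\]
The lemma now follows from \eqref{eq:npz-metric}, with $L=8c_1$.
\end{proof}

The next lemma is due to Zimmer \cite{Zim21}. We need the constant to be independent of the domain, so we recall the argument of \cite[Lemma~15.4]{Sar26} in our notation.

\begin{lemma}[The gradient of $\log K_D$]\label{lem:sbg}
The inequality \eqref{eq:sbg} holds with $A$ depending only on $n$.
\end{lemma}

\begin{proof}
A point $\zeta\in E(z,1/2)$ is the center of a translate of $E(z,1/2)$ contained in $D$. The mean-value inequality and \eqref{eq:npz-kernel} give
\[
 K_D(\zeta)\le\frac1{\Vol E(z,1/2)}\le CK_D(z).
\]
Hence $|K_D(\zeta,z)|\le K_D(\zeta)^{1/2}K_D(z)^{1/2}\le CK_D(z)$ on $E(z,1/2)$. Apply Cauchy's estimate to $\lambda\mapsto K_D(z+\lambda v,z)$ on the disc $|\lambda|<1/(2\norm v_z)$. This gives $|\partial K_D(z)(v)|\le CK_D(z)\norm v_z$, which is \eqref{eq:sbg}.
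\end{proof}

We can now construct the covering and its partition of unity.

\begin{lemma}[The covering]\label{lem:cover}
There are points $z_i\in D$ such that the ellipsoids $E_i=E(z_i,1)$ form a locally finite cover of $D$ that satisfies conditions \textup{(i)} and \textup{(iii)} of Theorem~\ref{thm:local-global} for $\psi=\log K_D$. The constants $N$ and $G$ depend only on $n$.
\end{lemma}

\begin{proof}
Put $\eps=1/(4+4L^2)$, and choose a maximal family of pairwise disjoint ellipsoids $E(z_i,\eps)$. It is countable. For $z\in D$, maximality gives an index $i$ and a point $\zeta\in E(z,\eps)\cap E(z_i,\eps)$. By Lemma~\ref{lem:slow}, $\norm{\cdot}_{z_i}\le L\norm\cdot_\zeta\le L^2\norm\cdot_z$, so
\[
 \norm{z-z_i}_{z_i}<L^2\eps+\eps=\tfrac14.
\]
Thus the ellipsoids $E(z_i,1/4)$ cover $D$.

Suppose next that $\zeta\in E_i$. Lemma~\ref{lem:slow} gives
\[
 \{x:\norm{x-z_i}_\zeta<\eps/L\}\subset E(z_i,\eps)\subset\{x:\norm{x-\zeta}_\zeta<2L\}.
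\]
The middle sets are disjoint. Comparing volumes, we see that $\zeta$ lies in at most $N=(2L^2/\eps)^{2n}$ of the $E_i$. The first inclusion also shows that $\Vol E(z_i,\eps)$ is bounded below for those $i$ for which $E_i$ meets a given compact subset of $D$. Since $D$ has finite volume, the cover is locally finite.

Finally, fix a smooth $\theta:\R\to[0,1]$ that equals $1$ on $[0,1/16]$ and vanishes on $[1/4,\infty)$. Put $\theta_i(\zeta)=\theta(\norm{\zeta-z_i}_{z_i}^2)$. By Lemma~\ref{lem:slow}, $|\ddbar\theta_i|_\psi\le CL$. The sum $\Theta=\sum\theta_i$ is at least $1$ and satisfies $|\ddbar\Theta|_\psi\le CLN$. The functions $\chi_i=\theta_i/\Theta$ therefore have the required properties.
\end{proof}

\section{Local projections and the proof of Theorem~\ref{thm:local-global}}\label{sec:gap}

In this section, we assume the hypotheses of Theorem~\ref{thm:local-global} and write $P=P_D$. We express $P$ as a norm limit of powers of an operator that is visibly bounded on $L^4$. The rate of convergence comes from the following estimate, for which see also \cite{BC00}.

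\begin{result}[Donnelly--Fefferman \cite{DF83}]\label{res:df}
There is an absolute constant $c_0$ with the following property. Let $D$ and $\psi$ be as in Theorem~\ref{thm:local-global}. If $\alpha$ is a smooth $\ddbar$-closed $(0,1)$-form with $|\alpha|_\psi\in L^2(D)$, then $\ddbar u=\alpha$ has a solution with
\[
 \int_D|u|^2\le c_0A\int_D|\alpha|_\psi^2.
\]
\end{result}

For $f\in L^2(D)$, put $g_i=P_{E_i}(f|_{E_i})$ and
\begin{equation}\label{eq:T}
 Tf=\sum_i(f-g_i)\one_{E_i}.
\end{equation}
Each summand defines an orthogonal projection of $L^2(D)$. Hence $T$ is self-adjoint, and
\[
 0\le\ip{Tf}f=\sum_i\int_{E_i}|f-g_i|^2\le N\norm f_2^2.
\]
It vanishes on $A^2(D)$, so $TP=PT=0$. The next lemma shows that $T$ is bounded below on the orthogonal complement of $A^2(D)$.

\begin{lemma}[The spectral gap]\label{lem:gap}
There is $\gamma\in(0,1)$, depending only on $A$, $N$ and $G$, such that
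\[
 \ip{Tf}f\ge\gamma\norm{f-Pf}_2^2,\qquad f\in L^2(D).
\]
\end{lemma}

\begin{proof}
The function $g=\sum\chi_ig_i$ is smooth on $D$. By convexity, $|f-g|^2\le\sum\chi_i|f-g_i|^2$, and therefore $\norm{f-g}_2^2\le\ip{Tf}f$. Since $\sum\ddbar\chi_i=0$, we have almost everywhere
\[
 \ddbar g=\sum_ig_i\,\ddbar\chi_i=\sum_i(g_i-f)\,\ddbar\chi_i.
\]
At each point at most $N$ terms are nonzero. Thus
\[
 \int_D|\ddbar g|_\psi^2\le NG^2\ip{Tf}f.
\]
Result~\ref{res:df} gives $u$ with $\ddbar u=\ddbar g$ and $\norm u_2^2\le c_0ANG^2\ip{Tf}f$. The function $g-u$ belongs to $A^2(D)$, and $Pf$ is the element of this space nearest to $f$. Consequently,
\[
 \norm{f-Pf}_2\le\norm{f-g}_2+\norm u_2\le\bigl(1+G\sqrt{c_0AN}\bigr)\ip{Tf}f^{1/2}.
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local-global}]
Put $S=I-T/N$ and $\lambda=1-\gamma/N\in(0,1)$. The operator $S$ is the identity on $A^2(D)$. On the orthogonal complement it satisfies $0\le S\le\lambda$, by Lemma~\ref{lem:gap}. Hence $S^l\to P$ in the operator norm of $L^2$, and telescoping gives
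\begin{equation}\label{eq:series}
 P=I-\sum_{l=0}^\infty R_l,\qquad R_l=N^{-1}S^lT,\qquad \norm{R_l}_{2}\le\lambda^l.
\end{equation}

We next bound the same operators on $L^4$. By H\"older's inequality and hypotheses (i) and (ii),
\[
 \norm{Tf}_4^4\le N^3\sum_i\int_{E_i}|f-g_i|^4
 \le N^3(1+M)^4\sum_i\int_{E_i}|f|^4\le N^4(1+M)^4\norm f_4^4.
\]
Thus $\norm{R_l}_4\le(2+M)^{l+1}$.

Choose $\vartheta\in(0,1)$ so small that $\lambda_*=\lambda^{1-\vartheta}(2+M)^\vartheta<1$, and define $p_*$ by $1/p_*=(1-\vartheta)/2+\vartheta/4$. The Riesz--Thorin theorem gives $\norm{R_l}_{p_*}\le(2+M)\lambda_*^l$. Each $R_l$ is self-adjoint, so the same bound holds for the exponent $p_*'$. By interpolation it holds for all exponents in between. For $p_*'\le p\le p_*$, the series in \eqref{eq:series} therefore converges in the operator norm of $L^p$, and
\[
 \norm P_p\le1+\frac{2+M}{1-\lambda_*}.
\]
This proves the theorem.
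\end{proof}

\section{Proof of Theorem~\ref{thm:main}(i)}\label{sec:convex}

In this section, we combine the two previous sections and record a consequence for the Bergman spaces $A^p(D)$ of holomorphic functions in $L^p(D)$. The local input is classical.

\begin{result}[Forelli--Rudin \cite{FR74}]\label{res:ball}
For $1<p<\infty$, the Bergman projection of the unit ball of $\C^n$ extends to a bounded projection of $L^p$ onto $A^p$.
\end{result}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Take $\psi=\log K_D$ and the cover of Lemma~\ref{lem:cover}. The gradient hypothesis of Theorem~\ref{thm:local-global} is Lemma~\ref{lem:sbg}. Each $E_i$ is a complex affine image of the unit ball. Such a map has constant Jacobian, so it intertwines the Bergman projections and preserves their $L^p$ norms. By Result~\ref{res:ball}, hypothesis (ii) holds with $M$ depending only on $n$. All four constants in Theorem~\ref{thm:local-global} thus depend only on $n$, and the assertion follows.
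\end{proof}

\begin{corollary}[Duality]\label{cor:dual}
Let $D\subset\C^n$ be a bounded $\C$-convex domain, and let $p_n'\le p\le p_n$. Then $P_D$ extends to a bounded projection of $L^p(D)$ onto $A^p(D)$, and the integral pairing identifies the dual of $A^p(D)$ with $A^{p'}(D)$.
\end{corollary}

\begin{proof}
The extension maps $L^p$ into $A^p$, since $A^p$ is closed and $L^2\cap L^p$ is dense. If $f\in A^p(D)$, then $Tf=0$ by Result~\ref{res:ball}, so $P_Df=f$ by \eqref{eq:series}. The same statements hold for $p'$. By the Hahn--Banach theorem, a functional on $A^p$ is represented by some $g\in L^{p'}$, and hence also by $P_Dg\in A^{p'}$. If $g\in A^{p'}$ annihilates $A^p$, then $\ip fg=\ip{P_Df}g=0$ for every $f\in L^p$, so $g=0$.
\end{proof}

\part{Obstructions on smoothly bounded domains}\label{part:negative}

\section{Domains of finite type and the proof of Theorem~\ref{thm:loss}}\label{sec:finite}

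In this section, we study the domain $\Omega=\Omega_{a,b}$ of \eqref{eq:domain}, with the notation of Subsection~\ref{sec:intro-loss}. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide constants that may depend on $n,a,b$ and on the exponents of the norms, but not on the large integer $m$.

\subsection{The boundary}
We first check the geometric assertions of the theorem.

\begin{lemma}\label{lem:type}
The set $\Omega$ is a bounded complete Reinhardt domain with real-analytic boundary. It is strongly pseudoconvex off the circle $\{z=0,\ |w|=1\}$, and it is pseudoconvex of type $2b$ on this circle.
\end{lemma}

\begin{proof}
Let $\rho=|w|^2+\varphi-1$. This function increases with the modulus of each coordinate, and its radial derivative is positive away from the origin. This proves the first sentence. Also $\rho$ is plurisubharmonic, and strictly so where $z\ne0$.

Let $\xi=(0,w_0)$ with $|w_0|=1$. We can write $\rho+1=|F|^2$, where $F$ is a polynomial map whose components include $w$ and the $b$th power of each coordinate of $z$. For a nonconstant curve germ $\Gamma(\lambda)$ through $\xi$, the map $H=F\circ\Gamma-F(\xi)$ vanishes to some order $l\le b\ord(\Gamma-\xi)$. In
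\[
 \rho\circ\Gamma=2\Ree\ip H{F(\xi)}+|H|^2,
\]
the first term is harmonic, so the coefficient of $\lambda^l\bar\lambda^l$ is positive. Hence $\ord(\rho\circ\Gamma)\le2b\ord(\Gamma-\xi)$. The line $\lambda\mapsto(\lambda,0,w_0)$ gives equality.
\end{proof}

\subsection{A chain of cells}
Let $\mu$ be Lebesgue measure on $\Omega$ if $\nu=1$, and surface measure on $\partial\Omega$ if $\nu=0$. Norms in the rest of this section are taken with respect to $\mu$. For measurable $h\ge0$ and $\lambda\ge0$,
\begin{equation}\label{eq:fibre}
 \int h(z)|w|^\lambda\,d\mu\asymp(\lambda+2)^{-\nu}\int_{\{\varphi<1\}}h\,(1-\varphi)^{\lambda/2+\nu}\,dV,
\end{equation}
with constants independent of $h$ and $\lambda$. For $\nu=1$, this follows by integrating in $w$. For $\nu=0$, parametrize the boundary by $w=(1-\varphi(z))^{1/2}e^{i\theta}$. Surface measure is then $\frac12|\nabla\rho|\,dV(z)\,d\theta$, and $|\nabla\rho|\asymp1$.

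Introduce the radii
\[
 r_0=m^{-(b-1)/(2ab)},\qquad r_1=m^{-1/(2b)}.
\]
Since $b\ge a+2$, we have $r_0<r_1$. By \eqref{eq:sigma} and the identity $j+1=ak$,
\begin{equation}\label{eq:radii}
 r_1=m^{-1/2}r_0^{-a},\qquad r_0^j=m^{(\sigma_0-k)/2},\qquad r_1^j=m^{(\sigma_1-k)/2},\qquad r_0^2r_1^{2k}=m^{-\sigma_0}.
\end{equation}
For $r_0\le r\le r_1$, define the cell
\[
 Z_r=\{z:r/2<|z_1|<r,\ |z'|<m^{-1/2}r^{-a}\}.
\]
On $Z_r$ we have $|z|\le2r_1$ and $|z_1|^{2a}|z'|^2\le1/m$, so $\varphi\lesssim1/m$. Moreover,
\begin{equation}\label{eq:cells}
 \Vol Z_r\asymp m^{-k}r^{-2j},\qquad \int_{Z_r}|z_1|^{2j}\,dV\asymp m^{-k}.
\end{equation}
Thus the two end cells have volumes comparable to $m^{-\sigma_0}$ and $m^{-\sigma_1}$, while $z_1^j$ has the same $L^2$ mass, up to constants, in all cells. This is the reason for the choice of $j$.

Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and put
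\[
 e_m=z_1^jw^m,\qquad f_m=\chi(|z_1|^2/r_0^2)\,e_m.
\]
The next lemma shows that the projection recovers $e_m$ from $f_m$, up to a logarithm.

\begin{lemma}[Projection of the first cell]\label{lem:project}
We have $\norm{e_m}_2^2\lesssim m^{-\nu-k}\log m$, and $\Pi f_m=c_me_m$ with $c_m\gtrsim1/\log m$.
\end{lemma}

\begin{proof}
Since $\varphi\ge|z'|^{2b}$ and $\varphi\ge|z_1|^{2a}|z'|^2$, for each $z_1\ne0$ we have
\begin{equation}\label{eq:inner}
 \int_{\C^k}e^{-m\varphi(z_1,z')}\,dV(z')\lesssim\min\{r_1^{2k},\ m^{-k}|z_1|^{-2ak}\}.
\end{equation}
Apply \eqref{eq:fibre} and the inequality $1-\varphi\le e^{-\varphi}$. We use the first bound in \eqref{eq:inner} for $|z_1|\le r_0$, and the second for $r_0<|z_1|<1$. This gives
\[
 m^\nu\norm{e_m}_2^2\lesssim r_0^{2j+2}r_1^{2k}+m^{-k}\int_{r_0}^1\frac{dr}r\lesssim m^{-k}\log m,
\]
where the last step uses \eqref{eq:radii}.

The domain is complete Reinhardt and $\mu$ is invariant under coordinate rotations. Hence the monomials form an orthogonal basis of the range of $\Pi$. The function $f_m$ transforms under these rotations in the same way as $e_m$, so it is orthogonal to every other monomial. Therefore $\Pi f_m=c_me_m$, with $c_m=\ip{f_m}{e_m}/\norm{e_m}_2^2$. The integrand of the numerator is nonnegative. On $Z_{r_0}$ the cutoff equals $1$ and $(1-\varphi)^{m+\nu}\gtrsim1$. By \eqref{eq:fibre} and \eqref{eq:cells}, the numerator is $\gtrsim m^{-\nu-k}$. This proves the lemma.
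\end{proof}

For $p>2$, the $L^p$ norm of $e_m$ is much larger than that of $f_m$, because $e_m$ reaches the smallest cell.

\begin{lemma}[The two ends of the chain]\label{lem:norms}
For $2\le p,q\le\infty$ and $s,t\ge0$,
\begin{align}
 \norm{f_m}_p&\lesssim m^{-\frac{\nu+k}2+(\nu+\sigma_0)(\frac12-\frac1p)},&
 \norm{e_m}_q&\gtrsim m^{-\frac{\nu+k}2+(\nu+\sigma_1)(\frac12-\frac1q)},\label{eq:lp}\\
 \norm{f_m}_{C^s}&\lesssim m^{s+(\sigma_0-k)/2},&
 \norm{e_m}_{C^t}&\gtrsim m^{t+(\sigma_1-k)/2}.\label{eq:holder}
\end{align}
\end{lemma}

\begin{proof}
The function $f_m$ is supported in $\{|z_1|^2\le2r_0^2\}$. For finite $p$, the formula \eqref{eq:fibre} and the first bound in \eqref{eq:inner} give
\[
 \norm{f_m}_p^p\lesssim r_0^{jp}m^{-\nu}r_0^2r_1^{2k}=r_0^{jp}m^{-\nu-\sigma_0}.
\]
For finite $q$, restricting the integral in \eqref{eq:fibre} to $Z_{r_1}$ gives
\[
 \norm{e_m}_q^q\gtrsim r_1^{jq}m^{-\nu}\Vol Z_{r_1}\asymp r_1^{jq}m^{-\nu-\sigma_1}.
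\]
With \eqref{eq:radii}, these are the estimates \eqref{eq:lp}. The cases $p=\infty$ and $q=\infty$ are the cases $s=0$ and $t=0$ of \eqref{eq:holder}.

We have $f_m=r_0^j\,h(z_1/r_0)\,w^m$ for a fixed $h\in C_c^\infty(\C)$, and $1/r_0\le m$. On the convex set $\{|w|\le1\}$, the derivatives of $f_m$ of order $l$ are therefore $\lesssim m^lr_0^j$. Interpolation between consecutive orders gives the first estimate in \eqref{eq:holder}. For the second, note that the circle
\[
 \theta\mapsto\bigl(r_1,0,(1-1/m)^{1/2}e^{i\theta}\bigr)
\]
lies in $\partial\Omega$ and has radius comparable to $1$. On it, $e_m$ equals $e^{im\theta}$ times a constant comparable to $r_1^j$. The $C^t$ norm of $e^{im\theta}$ is comparable to $m^t$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
The geometric assertions are in Lemma~\ref{lem:type}. All the spaces in (i) and (ii) embed continuously in $L^2$. By the closed graph theorem, if $\Pi$ maps one of them into another, then it does so boundedly. On the other hand, Lemmas~\ref{lem:project} and~\ref{lem:norms} give
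\[
 \frac{\norm{\Pi f_m}_q}{\norm{f_m}_p}\gtrsim\frac{m^{(\nu+\sigma_1)(\frac12-\frac1q)-(\nu+\sigma_0)(\frac12-\frac1p)}}{\log m},
 \qquad
 \frac{\norm{\Pi f_m}_{C^t}}{\norm{f_m}_{C^s}}\gtrsim\frac{m^{t-s+(\sigma_1-\sigma_0)/2}}{\log m}.
\]
Under the hypotheses of (i) and (ii) respectively, these quotients tend to infinity. The $f_m$ are smooth, so for $p=\infty$ the argument applies to $C^0$ as well. Since $\sigma_1>\sigma_0$, condition \eqref{eq:loss} holds whenever $p=q>2$. Self-adjointness gives unboundedness for $1<p<2$. Finally, (ii) applies with $t=s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loss}]
Take $b=a^2$ and let $a\to\infty$. Then $\sigma_0\to0$ and $\sigma_1\to n-2$. For $\nu=1$, the limit of \eqref{eq:loss} is the strict inequality assumed in (i). For $\nu=0$ and $p=\infty$, the limit is $(n-2)(\frac12-\frac1q)>0$. In both cases \eqref{eq:loss} holds for all large $a$.
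\end{proof}

\section{Weighted estimates at finite type}\label{sec:weights}

In this section, we compare the counterexamples with the method of Part~\ref{part:positive}. We show that the gradient bound \eqref{eq:sbg} fails on them. We then show that the loss in Corollary~\ref{cor:loss}(i) is close to the largest possible one. Both statements use the following theorem.

\begin{result}[Berndtsson--Charpentier \cite{BC00}]\label{res:bc}
Let $D$ be a bounded pseudoconvex domain. Let $\psi$ be smooth, plurisubharmonic and bounded below, and suppose that $|\partial\psi(v)|^2\le\eta\,\LL^\psi(\cdot\,;v)$ for some $0<\eta<1$. Then $P_D$ is bounded on $L^2(D,e^\psi dV)$.
\end{result}

Other domains on which \eqref{eq:sbg} fails are known, see \cite[Proposition~1.11]{Zim21}. In our examples, the failure has the same cause as the $L^p$ irregularity.

\begin{proposition}\label{prop:no-sbg}
For every $\eta>0$, the Bergman projection of $\Omega=\Omega_{a,b}$ is unbounded on $L^2(\Omega,K_\Omega^\eta\,dV)$. Consequently, \eqref{eq:sbg} fails on $\Omega$ for every $A$.
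\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec:finite} with $\nu=1$. Choose $C_0$, independent of $m$, such that $\varphi\le C_0/(4m)$ on $\{|z_1|<2r,\ |z'|<2m^{-1/2}r^{-a}\}$ for all $r_0\le r\le r_1$. For $i=0,1$, put
\[
 Y_i=\{(z,w):z\in Z_{r_i},\ 1-2C_0/m<|w|^2<1-C_0/m\}\subset\Omega.
\]
By \eqref{eq:cells}, $\int_{Y_i}|e_m|^2\asymp m^{-1-k}$.

For large $m$, each point of $Y_0$ is the center of a product of balls of radii $r_0$, $r_1$ and $C_0/(8m)$, in the variables $z_1$, $z'$ and $w$, that lies in $\Omega$. The mean-value inequality and \eqref{eq:radii} give $K_\Omega\lesssim m^{2+\sigma_0}$ on $Y_0$. On $Y_1$, orthogonality of the monomials and Lemma~\ref{lem:project} give
\[
 K_\Omega\ge\sum_{l=m}^{2m}\frac{|e_l|^2}{\norm{e_l}_2^2}\gtrsim\frac{m\,r_1^{2j}\,m^{1+k}}{\log m}=\frac{m^{2+\sigma_1}}{\log m}.
\]

Let $g_m=e_m\one_{Y_0}$. As in Lemma~\ref{lem:project}, $P_\Omega g_m=c_m'e_m$ with $c_m'\gtrsim1/\log m$. Integrating over $Y_1$ only in the numerator, we obtain
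\[
 \frac{\int_\Omega|P_\Omega g_m|^2K_\Omega^\eta}{\int_\Omega|g_m|^2K_\Omega^\eta}\gtrsim\frac{m^{\eta(\sigma_1-\sigma_0)}}{(\log m)^{2+\eta}}\longrightarrow\infty.
\]
This proves the first assertion. If \eqref{eq:sbg} held, then Result~\ref{res:bc} would apply to $\psi=\eta\log K_\Omega$ for $0<\eta<1/A$, and this contradicts the first assertion.
\end{proof}

The next proposition is a routine consequence of Result~\ref{res:bc}. We include it only as a measure of the sharpness of Corollary~\ref{cor:loss}.

\begin{proposition}\label{prop:upper}
Let $D\subset\C^n$ be a bounded domain with a smooth defining function $\rho$ that is plurisubharmonic in $D$. If $2<p,q\le\infty$ and $(n+1)(\frac12-\frac1q)<\frac12-\frac1p$, then $P_D$ maps $L^p$ into $L^q$.
\end{proposition}

\begin{proof}
The hypothesis forces $q<\infty$. Choose $\eta$ with $(n+1)(1-2/q)<\eta<1-2/p$, and write $\delta$ for the distance to $\partial D$. If $f\in L^p$, then $f\in L^2(\delta^{-\eta})$ by H\"older's inequality. Result~\ref{res:bc}, with $\psi=-\eta\log(-\rho)$, shows that $h=P_Df$ lies in $L^2(\delta^{-\eta})$. Each point is the center of a polydisc, with one radius $c\delta$ and $n-1$ radii $c\delta^{1/2}$, on which $\delta$ changes by a bounded factor. Hence $|h|^2\le C\delta^{\eta-n-1}$, and
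\[
 \int_D|h|^q\le C\int_D|h|^2\delta^{-(q/2-1)(n+1-\eta)}.
\]
By the choice of $\eta$, we have $(q/2-1)(n+1-\eta)<\eta$. The last integral is therefore finite.
\end{proof}

\section{Smooth convex domains and the proof of Theorem~\ref{thm:main}}\label{sec:smooth}

In this section, we prove part (iii) of the main theorem. We first show that every bounded convex domain passes its $L^p$ irregularity to a smooth convex domain with one more variable. We then apply this to a bounded piece of the tube over the light cone. We use twice the fact that $L^p$ norms are lower semicontinuous under weak convergence in $L^2$.

\begin{lemma}[A prescribed face]\label{lem:face}
Let $B\subset\C^d$ be a bounded convex domain. There is a bounded convex domain $\Omega\subset\C^{d+1}$ with $C^\infty$ boundary such that $\norm{P_B}_p\le\norm{P_\Omega}_p$ for all $1<p<\infty$.
\end{lemma}

\begin{proof}
Write $\overline B=\bigcap_i\{\ell_i\le0\}$ with countably many real affine functions $\ell_i$. Let $\kappa$ be a smooth convex function on $\R$ that vanishes on $(-\infty,0]$ and is positive elsewhere. If the numbers $\eps_i>0$ decrease fast enough, then $\Phi=\sum\eps_i\,\kappa\circ\ell_i$ is smooth, convex and nonnegative, with zero set $\overline B$. Its sublevel sets are bounded, because one of them is. Hence
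\[
 \Omega=\{(z,w):|w|^2+\Phi(z)<1\}
\]
is a bounded convex domain. Its boundary is smooth, since a convex function has no critical point above its minimum. With $U=\{\Phi<1\}$, we have
\begin{equation}\label{eq:face}
 \int_\Omega|h(z)w^m|^p=\frac{2\pi}{pm+2}\int_U|h|^p(1-\Phi)^{pm/2+1}.
\end{equation}

Let $f\in C_c(B)$. The projection $P_\Omega$ commutes with rotations of $w$, so $P_\Omega(fw^m)=g_mw^m$ with $g_m$ holomorphic on $U$. Since $\Phi=0$ on $B$, the formula \eqref{eq:face} gives
\begin{equation}\label{eq:gm}
 \norm{g_m}_{L^p(B)}\le\norm{P_\Omega}_p\norm f_{L^p(B)},\qquad
 \int_U|g_m|^2(1-\Phi)^{m+1}\le\norm f_{L^2(B)}^2.
\end{equation}
For a holomorphic polynomial $h$, the function $(g_m-f)w^m$ is orthogonal to $hw^m$. Thus
\[
 \int_B(g_m-f)\bar h=-\int_{U\setminus\overline B}g_m\bar h\,(1-\Phi)^{m+1}.
\]
The right side tends to zero, by the Cauchy--Schwarz inequality, the second bound in \eqref{eq:gm} and dominated convergence. The $g_m$ are bounded in $A^2(B)$, and polynomials are dense in this space because $B$ is bounded and convex. Hence $g_m\to P_Bf$ weakly in $L^2(B)$. The first bound in \eqref{eq:gm} now gives $\norm{P_Bf}_p\le\norm{P_\Omega}_p\norm f_p$, and the lemma follows by density.
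\end{proof}

For $d\ge3$, let
\[
 \Delta(y)=y_1^2-y_2^2-\dots-y_d^2,\qquad \Lambda=\{y\in\R^d:y_1>0,\ \Delta(y)>0\},\qquad \mathcal T=\R^d+i\Lambda.
\]
The Bergman kernel of the tube $\mathcal T$ is a constant multiple of $\Delta((z-\bar\zeta)/i)^{-d}$, see \cite{BB95,FK94}. The obstruction in the next lemma is that of B\'ekoll\'e and Bonami \cite{BB95}, and we recall its short proof.

\begin{lemma}[A piece of the tube]\label{lem:tube}
The Bergman projection of the bounded convex domain $B=\mathcal T\cap\{|z|<1\}$ is unbounded on $L^q$ for $1<q\le(3d-2)/(2d)$.
\end{lemma}

\begin{proof}
Let $e=(1,0,\dots,0)$, and let $f\in C_c(\mathcal T)$ be radial about $ie$, with integral one. By the mean-value property, $P_{\mathcal T}f(x+iy)$ is a nonzero multiple of $\Delta(y+e-ix)^{-d}$. For $u\in\Lambda$, a multiple of a Lorentz transformation takes $e$ to $u$. It has determinant $\Delta(u)^{d/2}$ and multiplies $\Delta$ by $\Delta(u)$. Changing variables by this map, we get
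\[
 \int_{\R^d}|\Delta(u-ix)|^{-dq}\,dx=c\,\Delta(u)^{-dq+d/2},
\]
where $c\in(0,\infty]$ does not depend on $u$. Write $y=(y_1,y')$. On the layer $|y'|>1$, $|y'|<y_1<|y'|+1$, we have $\Delta(y+e)\asymp|y'|$. Therefore
\[
 \int_{\mathcal T}|P_{\mathcal T}f|^q\gtrsim\int_1^\infty r^{-dq+d/2}\,r^{d-2}\,dr=\infty
 \qquad\text{if }dq\le\tfrac32d-1.
\]

The dilates $RB$ increase to $\mathcal T$ as $R\to\infty$, and $\norm{P_{RB}}_q=\norm{P_B}_q$. Extend $P_{RB}f$ by zero. These functions are bounded in $L^2(\mathcal T)$. Any weak limit $g$ is holomorphic on $\mathcal T$, and $f-g$ is orthogonal to $A^2(\mathcal T)$, since elements of this space restrict to elements of $A^2(RB)$. Thus $g=P_{\mathcal T}f$. It follows that $\norm{P_{\mathcal T}f}_q\le\norm{P_B}_q\norm f_q$, and so $\norm{P_B}_q=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) was proved in Section~\ref{sec:convex}. Part (ii) is the case $\nu=1$ of Theorem~\ref{thm:loss}, for example with $a=2$ and $b=4$. For part (iii), apply Lemma~\ref{lem:face} to the domain of Lemma~\ref{lem:tube} with $d=n-1$. The resulting smooth convex domain in $\C^n$ has a Bergman projection that is unbounded on $L^q$ for $1<q\le(3n-5)/(2n-2)$. The conjugates of these exponents are the finite $p\ge(3n-5)/(n-3)$.
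\end{proof}

\begin{thebibliography}{NRSW89}

\bibitem[APS04]{APS04} M. Andersson, M. Passare and R. Sigurdsson, \emph{Complex convexity and analytic functionals}, Progr. Math. 225, Birkh\"auser, 2004.

\bibitem[BS12]{BS12} D. Barrett and S. \c Sahuto\u glu, \emph{Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. 61 (2012), 187--198.

\bibitem[BB95]{BB95} D. B\'ekoll\'e and A. Bonami, \emph{Estimates for the Bergman and Szeg\H o projections in two symmetric domains of $\C^n$}, Colloq. Math. 68 (1995), 81--100.

\bibitem[BC00]{BC00} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000), 1--10.

\bibitem[CD06]{CD06} Ph. Charpentier and Y. Dupain, \emph{Estimates for the Bergman and Szeg\H o projections for pseudoconvex domains of finite type with locally diagonalizable Levi form}, Publ. Mat. 50 (2006), 413--446.

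\bibitem[Che17]{Che17} B.-Y. Chen, \emph{Bergman kernel and hyperconvexity index}, Anal. PDE 10 (2017), 1429--1454.

\bibitem[DAn82]{DAn82} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982), 615--637.

\bibitem[DF83]{DF83} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. 118 (1983), 593--618.

\bibitem[Dos04]{Dos04} M. Dostani\'c, \emph{Unboundedness of the Bergman projections on $L^p$ spaces with exponential weights}, Proc. Edinb. Math. Soc. 47 (2004), 111--117.

\bibitem[Du26]{Du26} Y.-H. Du, \emph{Failure of bounded $\ddbar$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem[EM17]{EM17} L. D. Edholm and J. D. McNeal, \emph{Bergman subspaces and subkernels: degenerate $L^p$ mapping and zeroes}, J. Geom. Anal. 27 (2017), 2658--2683.

\bibitem[Edi26]{Edi26} A. Edigarian, \emph{Non-comparable invariant metrics and failure of Gromov hyperbolicity on a real-analytic pseudoconvex domain}, arXiv:2610.36124.

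\bibitem[FK94]{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem[FR74]{FR74} F. Forelli and W. Rudin, \emph{Projections on spaces of holomorphic functions in balls}, Indiana Univ. Math. J. 24 (1974), 593--602.

\bibitem[Hed02]{Hed02} H. Hedenmalm, \emph{The dual of a Bergman space on simply connected domains}, J. Anal. Math. 88 (2002), 311--335.

\bibitem[Her83]{Her83} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983), 69--76.

\bibitem[H\"or83]{Hor83} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[Lue92]{Lue92} D. H. Luecking, \emph{Characterizations of certain classes of Hankel operators on the Bergman spaces of the unit disk}, J. Funct. Anal. 110 (1992), 247--271.

\bibitem[McN94]{McN94} J. D. McNeal, \emph{The Bergman projection as a singular integral operator}, J. Geom. Anal. 4 (1994), 91--103.

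\bibitem[MS94]{MS94} J. D. McNeal and E. M. Stein, \emph{Mapping properties of the Bergman projection on convex domains of finite type}, Duke Math. J. 73 (1994), 177--199.

\bibitem[MS97]{MS97} J. D. McNeal and E. M. Stein, \emph{The Szeg\H o projection on convex domains}, Math. Z. 224 (1997), 519--553.

\bibitem[NRSW89]{NRSW89} A. Nagel, J.-P. Rosay, E. M. Stein and S. Wainger, \emph{Estimates for the Bergman and Szeg\H o kernels in $\C^2$}, Ann. of Math. 129 (1989), 113--149.

\bibitem[NPZ11]{NPZ11} N. Nikolov, P. Pflug and W. Zwonek, \emph{Estimates for invariant metrics on $\C$-convex domains}, Trans. Amer. Math. Soc. 363 (2011), 6245--6256.

\bibitem[PS77]{PS77} D. H. Phong and E. M. Stein, \emph{Estimates for the Bergman and Szeg\H o projections on strongly pseudo-convex domains}, Duke Math. J. 44 (1977), 695--704.

\bibitem[Sar26]{Sar26} A. D. Sarkar, \emph{Gromov hyperbolicity, finite type, and subellipticity on $\C$-convex domains}, arXiv:2610.10445.

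\bibitem[TW05]{TW05} A. Toselli and O. Widlund, \emph{Domain decomposition methods: algorithms and theory}, Springer, 2005.

\bibitem[Zey13]{Zey13} Y. E. Zeytuncu, \emph{$L^p$ regularity of weighted Bergman projections}, Trans. Amer. Math. Soc. 365 (2013), 2959--2976.

\bibitem[Zey20]{Zey20} Y. E. Zeytuncu, \emph{A survey of the $L^p$ regularity of the Bergman projection}, Complex Anal. Synerg. 6 (2020), Paper No.~19.

\bibitem[Zim21]{Zim21} A. Zimmer, \emph{Compactness of the $\ddbar$-Neumann problem on domains with bounded intrinsic geometry}, J. Funct. Anal. 281 (2021), 108992.

\bibitem[Zim23]{Zim23} A. Zimmer, \emph{Hankel operators on domains with bounded intrinsic geometry}, J. Geom. Anal. 33 (2023).

\end{thebibliography}

\end{document}
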